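\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title[]{Anderson Localization for Stationary Ergodic Potentials: \\ Generic Failure in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any aperiodic measure-preserving action of $\Z^d$ by homeomorphisms of a compact metric space, a generic continuous sampling function gives lattice Schr\"odinger operators that almost surely have no eigenvalues. No repetition property is assumed. For $d=1$ it follows that the generic spectral type over every non-atomic ergodic system is singular continuous. For the Anderson model it follows that, in every dimension and at every disorder, a stationary perturbation of arbitrarily small supremum norm can remove all of the eigenvalues.
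\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

For a bounded potential $V:\Z^d\to\R$, we write $H_V$ for the Schr\"odinger operator that acts on $\ell^2(\Z^d)$ by
\begin{equation}\label{eq:H}
(H_Vu)(n)=\sum_{m:\,|m-n|=1}u(m)+V(n)u(n).
\end{equation}
In the Anderson model one takes $V(n)=U_n$, where the $U_n$ are bounded, non-constant, independent, and identically distributed. The model is said to be \emph{localized} if, with probability one, the eigenvectors of $H_V$ span $\ell^2(\Z^d)$. This always happens when $d=1$ (Kunz and Souillard, 1980; Carmona, Klein and Martinelli, 1987). It happens in every dimension when $U_0$ has a density with a sufficiently small supremum (Fr\"ohlich, Martinelli, Scoppola and Spencer, 1985; Aizenman and Molchanov, 1993).

One may ask how much of this survives when independence is replaced by stationarity and ergodicity. We find that nothing need survive, even if the new potential is a continuous function of the old one and is uniformly close to it.

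\begin{theorem}[No Stable Localization]\label{th:Anderson}
Let $d\geq 1$ and $\epsilon>0$, and let $(U_n:n\in\Z^d)$ be non-constant, independent, identically distributed random variables with values in a compact interval $J$. There is a continuous function $\varphi:J^{\Z^d}\to[-\epsilon,\epsilon]$ such that, for the stationary ergodic potential
$$
V(n)=U_n+\varphi\big((U_{n+k})_{k\in\Z^d}\big),
$$
the operator $H_V$ has no eigenvalues with probability one. If $d=1$, one can also arrange that its spectrum is purely singular continuous with probability one.
\end{theorem}

This is a special case of a theorem about arbitrary dynamics. Let $(T^n:n\in\Z^d)$ be an action by homeomorphisms of a compact metric space $\Omega$, and let $\mu$ be an invariant Borel probability measure. We call the system \emph{aperiodic} if $\mu\{\omega:T^n\omega=\omega\}=0$ for each $n\neq0$. A bounded Borel function $f:\Omega\to\R$ then defines stationary potentials and operators by
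$$
V_{f,\omega}(n)=f(T^n\omega)\quad\text{and}\quad H_{f,\omega}=H_{V_{f,\omega}}.
$$
We give the space $C(\Omega)$ of continuous real functions the supremum norm.

\begin{theorem}[Generic Absence of Eigenvalues]\label{th:generic}
For every $d\geq1$ and every aperiodic system $(\Omega,T,\mu)$, the set
\begin{equation}\label{eq:goodset}
\{f\in C(\Omega): H_{f,\omega}\text{ has no eigenvalues for $\mu$-almost every }\omega\}
\end{equation}
is a dense $G_\delta$ in $C(\Omega)$. If $d=1$ and $\mu$ is ergodic, then for a residual set of $f$ the spectrum of $H_{f,\omega}$ is purely singular continuous for $\mu$-almost every $\omega$.
\end{theorem}

Section \ref{se:conclusions} records two extensions and several problems. Before turning to the proofs, we describe the question that Theorem \ref{th:generic} answers.

\subsection*{Generic Spectral Type: Background and Earlier Results}

Simon (1995) showed that singular continuous spectrum is generic in many spaces of operators. For potentials on the lattice, his argument uses the topology of pointwise convergence. In that topology one can make a potential periodic outside of a large box at little cost. The situation is more rigid when the dynamics is fixed and the sampling function varies in $C(\Omega)$, since a small change of $f$ is then small at \emph{every} site.

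In this setting, one half of the picture has long been understood in dimension one. Avila and Damanik (2005, Theorem 1) proved the following.
\begin{equation}\label{eq:AD}
\parbox{0.85\textwidth}{\itshape If $d=1$ and $\mu$ is ergodic and non-atomic, then for a residual set of $f\in C(\Omega)$ the operator $H_{f,\omega}$ has no absolutely continuous spectrum for $\mu$-almost every $\omega$.}
\end{equation}

The other half concerns the point spectrum, and the closest earlier work is that of Boshernitzan and Damanik (2008). They proved that the set \eqref{eq:goodset} is residual when $d=1$ and the system has the \emph{metric repetition property}. This asks that, on a set of positive measure, the orbit should nearly repeat one of its initial segments many times in succession. Eigenvalues are then excluded by the lemma of Gordon (1976). The property holds for rotations of tori, and it holds for the skew-shift exactly when the frequency is not badly approximable. For $d\geq2$, Gordon and Nemirovski (2017) and Fan and Han (2018) obtained related results for quasi-periodic potentials under arithmetic conditions on the frequencies.

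All of these arguments depend on very good periodic approximations, and chaotic systems do not provide them. For a Bernoulli shift, a union bound shows that the repetition property fails. The known results for such systems point toward localization. Under suitable further hypotheses, it has been proved for smooth or H\"older sampling functions over hyperbolic dynamics by Bourgain and Schlag (2000) and by Avila, Damanik and Zhang (2024).

There is also a well-known instability of a different kind. Gordon (1994) and del Rio, Makarov and Simon (1994) showed that a generic rank-one perturbation removes the eigenvalues that lie in the essential spectrum of an operator with a cyclic vector. There one changes a single site of a single realization. The result is not a stationary potential, and the exceptional couplings may well form a null set.

One is left with a basic question. Is the absence of eigenvalues generic over \emph{every} aperiodic system, as the absence of absolutely continuous spectrum is in \eqref{eq:AD}? As far as we know, this has been open even for the one-dimensional Bernoulli shift. Theorem \ref{th:generic} gives an affirmative answer in all dimensions. In particular, it covers Bernoulli shifts, hyperbolic toral automorphisms, skew-shifts with any irrational frequency, and all aperiodic actions of $\Z^d$ by translations of a torus.

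\subsection*{Remarks on the Method and Its Sources}

The notion of twins comes from the counterexample of Arlotto and Steele (2016) to an ergodic version of the Beardwood--Halton--Hammersley theorem. They use tiny shifts of blocks to plant ``twin cities,'' or points that are much closer together than a random sample would allow. They make the block operation stationary, and they repeat it along a sequence of scales chosen so that no stage undoes the work of an earlier one.

Our argument has a similar outline, but our twins live on the energy axis. If an eigenvector is concentrated on a patch of sites, then adding a constant $t$ to the potential on that patch moves its eigenvalue by about $t$. With shifts of size at most $\epsilon$, we can therefore try to push the eigenvalues of many patches to within a distance $s\ll\epsilon$ of a common value. A lattice operator does not have room for so many nearly equal eigenvalues. Hence most of the eigenvectors must cease to be concentrated on their patches.

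The twins cannot be made by copying blocks, since a copy is not a small perturbation. They must be tuned, and the tuning of one patch disturbs the others by much more than $s$. The new step is to tune all of the patches in a block at once by Brouwer's fixed point theorem. This requires no estimate of any tunneling amplitude, which is why the dimension plays no role.

Two further ingredients are borrowed. The lack of room is the continuity of the density of states, due to Craig and Simon (1983) and Delyon and Souillard (1984), and we reprove it in the uniform form that we need. The use of semicontinuity follows Simon (1995) and Avila and Damanik (2005), and the latter also pass from measurable to continuous sampling functions in this way.

Since $H_V$ has real matrix entries, we may take all vectors to be real. The system $(\Omega,T,\mu)$ is fixed and aperiodic throughout, and it need not be ergodic except where \eqref{eq:AD} is used.

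\section{Two Properties of Spectral Measures}\label{se:spectral}

We let $S_R=\{n\in\Z^d:|n|_\infty\leq R\}$, and we let $\VV_K=[-K,K]^{\Z^d}$ with the compact product topology. If $V\in\VV_K$, then $\|H_V\|\leq K+2d$. The spectral measure of a unit vector $v$ is the probability measure given by
$$
\nu_{V,v}(I)=\|\1_I(H_V)v\|^2 .
$$
For $z\in\Z^d$ we define the translate $v_z$ by $v_z(n)=v(n-z)$. Conjugation by this translation gives
\begin{equation}\label{eq:covariance}
\nu_{V_{f,\omega},\,v_z}=\nu_{V_{f,T^z\omega},\,v}.
\end{equation}

The next definition expresses the idea that $v$ is close to an eigenvector.

\begin{definition}[Held Vectors and Their Levels]
A potential $V$ \emph{holds} the unit vector $v$ if $\nu_{V,v}$ has an atom of mass at least $31/32$. The location of this atom is the \emph{level} of $v$, and it is denoted by $\lambda(V,v)$.
\end{definition}

\begin{lemma}[Dependence on the Potential]\label{lm:continuity}
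Fix $K$ and a unit vector $v$.
\begin{enumerate}
\item[(i)] For each continuous $h:\R\to\R$, the map $V\mapsto\int h\,d\nu_{V,v}$ is continuous on $\VV_K$.
\item[(ii)] The potentials that hold $v$ form a closed subset of $\VV_K$, and $\lambda(\cdot,v)$ is continuous on this subset.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V_j\to V$ in $\VV_K$, then the uniformly bounded operators $H_{V_j}$ converge strongly to $H_V$. This gives (i) for polynomials, and the Weierstrass theorem gives it for all $h$.

Now suppose that each $V_j$ holds $v$, and let $\lambda$ be a limit point of the bounded sequence $\lambda(V_j,v)$. By (i) and the portmanteau theorem, we have $\nu_{V,v}([\lambda-r,\lambda+r])\geq31/32$ for every $r>0$. Thus $V$ holds $v$ with level $\lambda$. Since the level is unique, it is the only limit point, and (ii) follows.
\end{proof}

The second property says that a stationary potential cannot put much spectral mass in a very short interval. It is essential that the length of the interval depends on the sampling function only through its supremum norm.

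\begin{lemma}[No Crowding of Levels]\label{lm:crowding}
Given $K$, $R$, and $\eta>0$, there is an $s\in(0,1)$ such that
$$
\int \nu_{V_{f,\omega},\,v}([E-s,E+s])\,d\mu(\omega)\leq\eta
$$
for all Borel functions $f$ with $|f|\leq K$, all unit vectors $v$ supported in $S_R$, and all $E\in\R$.
\end{lemma}

\begin{proof}
We may assume that $|E|\leq K+2d+1$, since otherwise the interval misses the spectrum. Fix $V\in\VV_K$, and put $H=H_V$ and $P=\1_{[E-s,E+s]}(H)$. For $\ell\geq3$ we let $Q=\{1,\ldots,\ell\}^d$, and we let
$$
Q'=\{n\in Q: n_1\in\{1,2\}\text{ or } n_j\in\{1,\ell\}\text{ for some }j\geq2\}.
$$
Note that $|Q'|\leq2d\ell^{d-1}$.

If $n\in Q\setminus Q'$ and $n'=n-(1,0,\ldots,0)$, then \eqref{eq:H} gives
$$
u(n)=((H-E)u)(n')-(V(n')-E)u(n')-\sum_{|m-n'|=1,\ m\neq n}u(m).
$$
Every site on the right lies in $Q$ and has a smaller first coordinate than $n$. Hence, if $u$ vanishes on $Q'$, induction on $n_1$ shows that $|u(n)|\leq b^{n_1}\|(H-E)u\|$ for all $n\in Q$, where $b=2K+4d+1$. With $C=\ell^db^{2\ell}$, we then have
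\begin{equation}\label{eq:continuation}
\|\1_Qu\|^2\leq C\|(H-E)u\|^2\quad\text{whenever $u$ vanishes on }Q'.
\end{equation}

The positive operator $P\1_QP$ has norm at most one and rank at most $\ell^d$. The vectors $u$ for which $Pu$ vanishes on $Q'$ form a subspace of codimension at most $|Q'|$, and on this subspace \eqref{eq:continuation} gives
$$
\langle u,P\1_QPu\rangle\leq C\|(H-E)Pu\|^2\leq Cs^2\|u\|^2 .
$$
By the min-max principle, at most $|Q'|$ eigenvalues of $P\1_QP$ exceed $Cs^2$. Taking the trace, we find
$$
\sum_{n\in Q}\|P\delta_n\|^2\leq 2d\ell^{d-1}+\ell^dCs^2 .
$$

We now take $V=V_{f,\omega}$ and integrate. By \eqref{eq:covariance}, the integral of $\|P\delta_n\|^2$ does not depend on $n$, so it is at most $2d/\ell+Cs^2$. The Cauchy--Schwarz inequality gives $\|Pv\|^2\leq\sum_{n\in S_R}\|P\delta_n\|^2$. It therefore suffices to choose first $\ell$ and then $s$ so that $|S_R|(2d/\ell+Cs^2)\leq\eta$.
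\end{proof}

\section{Twin Levels in a Finite Block}\label{se:twins}

This section is deterministic. We fix $K\geq1$, $0<\epsilon\leq1$, $s>0$, and a unit vector $v$ that is supported in $S_R$. The set $z+S_R$ is called the \emph{patch} of $z$. We first check that a full shift of a patch moves its level by a definite amount, whatever is done at the other sites.

\begin{lemma}[Shifting a Patch Shifts Its Level]\label{lm:shift}
Suppose that $|W|\leq\epsilon$ and that both $V$ and $V+W$ hold $v_z$. If $W=\epsilon$ on the patch of $z$, then
$$
\lambda(V+W,v_z)\geq\lambda(V,v_z)+\epsilon/2.
$$
If $W=-\epsilon$ on the patch of $z$, then $\lambda(V+W,v_z)\leq\lambda(V,v_z)-\epsilon/2$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(V,v_z)$ and $\lambda'=\lambda(V+W,v_z)$. Let $P$ be the projection on the $\lambda$-eigenspace of $H_V$, and set $\psi=Pv_z/\|Pv_z\|$. Since $\langle\psi,v_z\rangle=\|Pv_z\|\geq31/32$, we have $\|\psi-v_z\|\leq1/4$. In the same way, $H_{V+W}$ has a unit eigenvector $\psi'$ with eigenvalue $\lambda'$ such that $\|\psi'-v_z\|\leq1/4$. In particular, $0<\langle\psi',\psi\rangle\leq1$.

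The two eigenvalue equations give
\begin{align*}
(\lambda'-\lambda)\langle\psi',\psi\rangle&=\langle\psi',W\psi\rangle\\
&=\langle v_z,Wv_z\rangle+\langle\psi'-v_z,W\psi\rangle+\langle v_z,W(\psi-v_z)\rangle .
\end{align*}
The first summand equals $\epsilon$ in the first case and $-\epsilon$ in the second. Each of the other two summands is at most $\epsilon/4$ in absolute value, so both assertions follow.
\end{proof}

The levels will be pushed toward the finite grid
\begin{equation}\label{eq:grid}
\Gamma=\tfrac{\epsilon}{2}\,\Z\cap[-K-2d,\,K+2d].
\end{equation}
To sense on which side of a grid point a level lies, we use the ramp function
$$
h(x)=\max\{-1,\min\{1,x/s\}\}.
$$
A continuous function on the compact space $\VV_K$ is uniformly continuous. By Lemma \ref{lm:continuity}, there is therefore an integer $M\geq R$ such that, for all $E\in\Gamma$ and all $V',V''\in\VV_K$ that agree on $z+S_M$, one has
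\begin{equation}\label{eq:M}
\Big|\int h(x-E)\,d\nu_{V',v_z}(x)-\int h(x-E)\,d\nu_{V'',v_z}(x)\Big|\leq\frac12 .
\end{equation}
By translation, the same $M$ serves for all $z$. It depends only on $K$, $\epsilon$, $s$, and $v$.

Now take $V\in\VV_{K-1}$ and a finite set $Z$ of sites with disjoint patches, and suppose that $V$ holds $v_z$ for each $z\in Z$. The \emph{target} $E_z$ is the point of $\Gamma$ that is nearest to $\lambda(V,v_z)$, where we take the smaller point in case of a tie. Thus we have
\begin{equation}\label{eq:target}
|E_z-\lambda(V,v_z)|\leq\epsilon/4 .
\end{equation}
Sites with the same target are the prospective twins. For each $t\in[-\epsilon,\epsilon]^Z$ we set
$$
W_t=\sum_{z\in Z}t_z\1_{z+S_R}\quad\text{and}\quad F_z(t)=\int h(x-E_z)\,d\nu_{V+W_t,\,v_z}(x).
$$

\begin{definition}[Balanced Shifts]
The vector $t$ is \emph{balanced} if for every $z\in Z$ one has the two implications
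$$
F_z(t)\geq\tfrac14\ \Longrightarrow\ t_z=-\epsilon
\qquad\text{and}\qquad
F_z(t)\leq-\tfrac14\ \Longrightarrow\ t_z=\epsilon .
$$
\end{definition}

Informally, a level may sit above its target only if its patch has already been lowered as far as the rules permit, and similarly for a level below its target.

\begin{lemma}[Simultaneous Tuning]\label{lm:Brouwer}
There is a balanced vector $t$ whose coordinates are rational multiples of $\epsilon$.
\end{lemma}

\begin{proof}
Each $F_z$ is continuous by Lemma \ref{lm:continuity}, so the map
$$
t\longmapsto\big(\max\{-\epsilon,\min\{\epsilon,\,t_z-F_z(t)\}\}\big)_{z\in Z}
$$
is a continuous map of the cube $[-\epsilon,\epsilon]^Z$ into itself. By Brouwer's theorem it has a fixed point $t^*$. At this point, $F_z(t^*)>0$ forces $t^*_z=-\epsilon$, and $F_z(t^*)<0$ forces $t_z^*=\epsilon$.

We keep the coordinates of $t^*$ that equal $\pm\epsilon$, and we move the others to rational multiples of $\epsilon$ so slightly that each $F_z$ changes by less than $1/4$. The resulting vector is balanced.
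\end{proof}

The next lemma shows that a balanced shift produces twins wherever it does not release a vector. It also shows that this conclusion does not depend on what happens far away.

\begin{lemma}[Held Vectors Reach Their Targets]\label{lm:twins}
Let $t$ be balanced and let $z\in Z$. Suppose that $|W|\leq\epsilon$ and that $W=W_t$ on $z+S_M$. If $V+W$ holds $v_z$, then
$$
|\lambda(V+W,v_z)-E_z|<s .
$$
\end{lemma}

\begin{proof}
Suppose that $\lambda(V+W,v_z)\geq E_z+s$. The function $h(\cdot-E_z)$ then equals one at the level, so
$$
\int h(x-E_z)\,d\nu_{V+W,\,v_z}(x)\geq\frac{31}{32}-\frac1{32}=\frac{15}{16}.
$$
From \eqref{eq:M} we get $F_z(t)\geq7/16$, and since $t$ is balanced we must have $t_z=-\epsilon$. The patches are disjoint and $M\geq R$, so $W=-\epsilon$ on the patch of $z$. Lemma \ref{lm:shift} and \eqref{eq:target} now give $\lambda(V+W,v_z)\leq E_z-\epsilon/4$, which is a contradiction. The case $\lambda(V+W,v_z)\leq E_z-s$ is symmetric.
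\end{proof}

\section{Passage from Blocks to a Stationary Perturbation}\label{se:stationary}

To make the block operation stationary, we use the Rokhlin lemma for $\Z^d$ (Conze, 1972; Katznelson and Weiss, 1972). It asserts that, for an aperiodic system, for any cube $\Lambda=\{0,\ldots,N-1\}^d$, and for any $\delta>0$, there is a Borel set $B$ such that the sets $T^nB$, $n\in\Lambda$, are disjoint and have total measure at least $1-\delta$.

We call a Borel set $A\subseteq\Omega$ \emph{$R$-sparse} if $A\cap T^nA=\emptyset$ whenever $0<|n|_\infty\leq2R$. In that case, for each $\omega$, the sites $z$ with $T^z\omega\in A$ have disjoint patches.

\begin{proposition}[Stationary Twinning]\label{pr:twinning}
Let $v$ be a unit vector supported in $S_R$, let $A$ be $R$-sparse, and let $f\in C(\Omega)$. For each $0<\epsilon\leq1$ and $\eta>0$ there is a Borel function $g$ with $|g|\leq\epsilon$ such that
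$$
\mu\{\omega\in A:\text{ both $V_{f,\omega}$ and $V_{f+g,\omega}$ hold $v$}\}\leq\eta .
$$
\end{proposition}

\begin{proof}
The order of the choices matters. We first put $K=\|f\|_\infty+1$ and define $\Gamma$ by \eqref{eq:grid}. Next, Lemma \ref{lm:crowding} gives an $s$ such that
\begin{equation}\label{eq:schoice}
\sum_{E\in\Gamma}\int\nu_{V_{f+g,\omega},\,v}([E-s,E+s])\,d\mu(\omega)\leq\frac\eta4
\end{equation}
for \emph{every} Borel function $g$ with $|g|\leq\epsilon$. We then choose $M$ as in \eqref{eq:M}.

Finally, we set $\Lambda^\circ=\{z:z+S_M\subseteq\Lambda\}$. Since $|\Lambda^\circ|/|\Lambda|\to1$ as $N\to\infty$, we can choose $N$ and a Rokhlin base $B$ for which the core
$$
\Omega^\circ=\bigcup_{z\in\Lambda^\circ}T^zB
$$
has measure at least $1-\eta/2$.

For each $\omega\in B$, we apply the construction of Section \ref{se:twins} to the potential $V=V_{f,\omega}$ and the set
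$$
Z(\omega)=\{z\in\Lambda^\circ: T^z\omega\in A\text{ and $V_{f,\omega}$ holds }v_z\}.
$$
By Lemma \ref{lm:continuity}, the set $Z(\omega)$ and its targets are Borel functions of $\omega$, and they take only finitely many values. For each such value, we enumerate the vectors of $[-\epsilon,\epsilon]^{Z(\omega)}$ whose coordinates are rational multiples of $\epsilon$, and we let $t(\omega)$ be the first one that is balanced. It exists by Lemma \ref{lm:Brouwer}, and it is a Borel function of $\omega$ by Lemma \ref{lm:continuity}. We now define
$$
g(T^n\omega)=W_{t(\omega)}(n)\quad\text{for }\omega\in B\text{ and }n\in\Lambda,
$$
and we put $g=0$ elsewhere. This is a Borel function with $|g|\leq\epsilon$.

Consider a point $\omega'\in A\cap\Omega^\circ$ for which both $V_{f,\omega'}$ and $V_{f+g,\omega'}$ hold $v$. We can write $\omega'=T^z\omega$ with $\omega\in B$ and $z\in\Lambda^\circ$. By \eqref{eq:covariance}, we have $z\in Z(\omega)$, and $V_{f+g,\omega}$ holds $v_z$. The perturbation $W=V_{g,\omega}$ agrees with $W_{t(\omega)}$ on $\Lambda$, and hence on $z+S_M$. Lemma \ref{lm:twins} therefore places the new level within $s$ of $\Gamma$. Using \eqref{eq:covariance} again, we get
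$$
\sum_{E\in\Gamma}\nu_{V_{f+g,\omega'},\,v}([E-s,E+s])\geq\frac{31}{32}>\frac12 .
$$
By \eqref{eq:schoice} and Markov's inequality, such points $\omega'$ have measure at most $\eta/2$. The complement of $\Omega^\circ$ contributes at most another $\eta/2$.
\end{proof}

Two matters remain. The function $g$ is not continuous, and the perturbed potential might hold $v$ at some points where the original one did not. Both are dealt with by the semicontinuity of
$$
\Psi_{v,A}(f)=\mu\{\omega\in A: V_{f,\omega}\text{ holds }v\}.
$$

\begin{proposition}[Release of a Vector Is Open and Dense]\label{pr:opendense}
Let $v$ be a unit vector supported in $S_R$, let $A$ be $R$-sparse, and let $\eta>0$. Then the set $\{f\in C(\Omega):\Psi_{v,A}(f)<\eta\}$ is open and dense in $C(\Omega)$.
\end{proposition}

\begin{proof}
Suppose that $f_1,f_2,\ldots$ are uniformly bounded Borel functions that converge to $f$ almost everywhere. Since $\mu$ is invariant, we have $V_{f_j,\omega}\to V_{f,\omega}$ in the product topology for almost every $\omega$. By Lemma \ref{lm:continuity}(ii) and dominated convergence, it follows that
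\begin{equation}\label{eq:nonew}
\mu\{\omega: V_{f_j,\omega}\text{ holds $v$ but $V_{f,\omega}$ does not}\}\longrightarrow0 .
\end{equation}
In particular, we have
\begin{equation}\label{eq:usc}
\limsup_{j\to\infty}\Psi_{v,A}(f_j)\leq\Psi_{v,A}(f),
\end{equation}
and this shows that our set is open.

To prove density, we fix $f\in C(\Omega)$ and $r>0$. Let $g_j$ be the function given by Proposition \ref{pr:twinning} when both $\epsilon$ and the error bound equal $1/j$. That proposition, together with \eqref{eq:nonew} for $f_j=f+g_j$, shows that $\Psi_{v,A}(f+g_j)\to0$. We fix a $j>1/r$ with $\Psi_{v,A}(f+g_j)<\eta$.

By Lusin's theorem and the Tietze extension theorem, $g_j$ is the almost everywhere limit of continuous functions that are bounded by $1/j$. By \eqref{eq:usc}, one of these functions, say $\widetilde g$, satisfies $\Psi_{v,A}(f+\widetilde g)<\eta$. Since $\|\widetilde g\|_\infty<r$, the proof is complete.
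\end{proof}

\section{Iteration and Parameter Choices: Proof of Theorem \ref{th:generic}}\label{se:iteration}

Let $\DD$ be a countable set of finitely supported unit vectors that is dense in the unit sphere of real $\ell^2(\Z^d)$. For each $v\in\DD$ we fix an $R(v)$ such that $v$ is supported in $S_{R(v)}$. We also fix a countable base for the topology of $\Omega$. A pair $(v,A)$ is \emph{admissible} if $v\in\DD$ and $A$ is an $R(v)$-sparse member of this base.

\begin{lemma}[A Countable Test for Eigenvalues]\label{lm:test}
A function $f\in C(\Omega)$ belongs to the set \eqref{eq:goodset} if and only if $\Psi_{v,A}(f)=0$ for every admissible pair $(v,A)$.
\end{lemma}

\begin{proof}
An operator with no eigenvalues holds no vector, so the condition is necessary.

For the converse, suppose that $T^n\omega\neq\omega$ for all $n\neq0$. By continuity, for each $R$ the point $\omega$ has an $R$-sparse neighborhood in the base. Hence, for each $v\in\DD$, the sets $A$ for which $(v,A)$ is admissible cover almost all of $\Omega$. The condition therefore implies that, for almost every $\omega$, the potential $V_{f,\omega}$ holds no member of $\DD$.

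If $H_{f,\omega}$ had a real unit eigenvector $\psi$, then some $v\in\DD$ would satisfy $\langle\psi,v\rangle^2\geq31/32$, and this $v$ would be held. Thus, for almost every $\omega$, there are no eigenvalues.
\end{proof}

Lemma \ref{lm:test} and Proposition \ref{pr:opendense} show that \eqref{eq:goodset} is the intersection of countably many open sets. To see that it is dense, we list the admissible pairs so that each one occurs infinitely often, and we write $\Psi_j$ for the functional of the $j$th pair. We start from any open ball $\BB_0$ in $C(\Omega)$, and for $j\geq1$ we apply two rules.

\medskip
\noindent\textsc{Rule 1.} Choose $f_j\in\BB_{j-1}$ such that $\Psi_j(f_j)<1/j$.

\smallskip
\noindent\textsc{Rule 2.} Choose an open ball $\BB_j$ with center $f_j$ and radius at most $1/j$ such that its closure lies in $\BB_{j-1}$ and such that $\Psi_j<1/j$ throughout $\BB_j$.
\medskip

The first rule plants a new generation of twins, and it can be met by the density in Proposition \ref{pr:opendense}. The second rule protects that generation from all later stages, and it can be met by the openness.

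The functions $f_j$ converge uniformly to a function $f^*$ that lies in every $\BB_j$. For each admissible pair, we then have $\Psi_{v,A}(f^*)<1/j$ for infinitely many $j$, so $\Psi_{v,A}(f^*)=0$. By Lemma \ref{lm:test}, the function $f^*\in\BB_0$ belongs to \eqref{eq:goodset}. This proves the first assertion of Theorem \ref{th:generic}.

An aperiodic invariant probability measure has no atoms. When $d=1$ and $\mu$ is ergodic, we can therefore intersect \eqref{eq:goodset} with the residual set in \eqref{eq:AD}, and this gives the second assertion. \qed

\section{Theorem \ref{th:generic} Implies Theorem \ref{th:Anderson}}\label{se:Anderson}

We take $\Omega=J^{\Z^d}$ with the shifts $(T^n\omega)_k=\omega_{n+k}$, and we let $\mu$ be the law of $(U_n:n\in\Z^d)$. This product measure is ergodic. It is also aperiodic, since $T^n\omega=\omega$ with $n\neq0$ requires the independent, non-constant variables $U_0,U_n,U_{2n},\ldots$ to be all equal, and this event has probability zero.

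The Anderson potential corresponds to the continuous function $f_0(\omega)=\omega_0$. By Theorem \ref{th:generic}, there is an $f$ in the set \eqref{eq:goodset} with $\|f-f_0\|_\infty\leq\epsilon$. When $d=1$, we can take $f$ in the residual set of the second assertion. The function $\varphi=f-f_0$ then has the required properties, and the potential is stationary and ergodic because it is a factor of an independent field. \qed

\section{Extensions and Open Problems}\label{se:conclusions}

Apart from boundedness, reality, and translation invariance, the form of the hopping term was used only in the continuation bound \eqref{eq:continuation}. The first assertion of Theorem \ref{th:generic} therefore remains true if the sum in \eqref{eq:H} is replaced by $\sum_kc_ku(n+k)$, where the real coefficients $c_k=c_{-k}$ are supported in some $S_r$ and $c_k\neq0$ for some $k\neq0$. To see this, let $k^*$ be the lexicographically largest $k$ with $c_k\neq0$, and let $Q'$ be the boundary layer of $Q$ of width $2r$. For $n\in Q\setminus Q'$, the equation at $n-k^*$ expresses $u(n)$ through sites of $Q$ that precede $n$ lexicographically. Induction in this order gives \eqref{eq:continuation} with a different constant.

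There is also a topological version of the conclusion. For a continuous $f$, Lemma \ref{lm:continuity}(ii) shows that the set of $\omega$ for which no member of $\DD$ is held is a $G_\delta$. This is exactly the set on which $H_{f,\omega}$ has no eigenvalues. For $f$ in \eqref{eq:goodset} it has full measure, so it is residual in the support of $\mu$.

Several questions are beyond the reach of the method. First, when $d\geq2$ we show only that the generic spectrum is continuous. It would be interesting to know whether it is singular continuous, at least near the strongly disordered Anderson model. This would call for a higher-dimensional analog of \eqref{eq:AD}.

Second,$f^*$ is continuous, but we have no useful control of its modulus of continuity. In view of the localization theorems for H\"older functions over hyperbolic systems, one would like to find the modulus at which the transition occurs.

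Third, a potential that satisfies the hypothesis of Gordon's lemma continues to do so after multiplication by any constant, whereas our tuning is tied to one value of the coupling. We do not know whether, over a Bernoulli shift, a generic $f$ has the property that $\kappa f$ belongs to \eqref{eq:goodset} for almost every real $\kappa$.

Finally, the Rokhlin lemma and Lemma \ref{lm:crowding} both use the fact that a large cube has a small boundary. Whether stationary twins can destroy localization on a regular tree remains open.

\end{document}
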